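\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Critical growth in one-radius theorems\\ for harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuous function which, at each point $x$, equals its mean on one ball or one sphere of radius $r(x)$ need not be harmonic. We determine how fast a non-harmonic function of this kind has to grow. If $r(x)\le\rho(|x|)$, where $\rho$ is $1$-Lipschitz, then the critical growth on $\R^d$ and on balls is $\exp(\kappa\int_0^{|x|}ds/\rho(s))$: a small $\kappa$ forces harmonicity, a large $\kappa$ does not. This holds for volume means in all dimensions and for spherical means if $d\ge3$, with no regularity assumption and no lower bound on $r$. The bounded case answers Littlewood's one-sphere problem for $d\ge 3$. Locally, radii $r\le\ve$ force a function to be harmonic up to an error $O(e^{-\kappa/\ve})$.

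For circles in the plane and bounded radii, the critical growth is not exponential, but exactly $\ln|x|$.
\end{abstract}

\section{Introduction and results}

By Gauss's theorem, the value $f(x)$ of a harmonic function is its average $\lambda_{x,t}(f)$ on the closed ball $B(x,t)$, and also its average $\sigma_{x,t}(f)$ on the sphere $S(x,t)$. If only one radius is available at each point, the converse fails, as an unbounded example of Littlewood shows (see \cite{Li} and \cite[Section 3.2]{Ku}). We shall find out how large a counterexample has to be.

Throughout, $\mu$ denotes one of the following means on $\R^d$:
$$
\mu=\lambda,\quad d\ge1,\qquad\text{or}\qquad \mu=\sigma,\quad d\ge3 .
$$
Given a function $r>0$, we call $f$ \emph{$(\mu,r)$-median} on a set if $\mu_{x,r(x)}(f)=f(x)$ for all $x$ in this set, and \emph{$(\mu,r)$-supermedian} if $\mu_{x,r(x)}(f)\le f(x)$ there. It is understood that $B(x,r(x))$ lies in the domain of $f$.

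\begin{theorem}\label{main}
There are constants $0<\kappa<\kappa'$, depending only on $d$, with the following properties. Let $0<R\le\infty$, $U:=\{x\in\R^d\colon|x|<R\}$, let $\rho\colon[0,R)\to(0,\infty)$ satisfy
$$
|\rho(s)-\rho(t)|\le|s-t|,\qquad s+\rho(s)\le R,
$$
and put $\vp(s):=\int_0^s dt/\rho(t)$.
\begin{enumerate}
\item[\rm1.] Let $0<r(x)\le\rho(|x|)$, and let $f$ be a continuous $(\mu,r)$-median function on $U$ such that, for some $C>0$,
\begin{equation}\label{growth}
|f(x)|\le Ce^{\kappa\vp(|x|)}\qquad(x\in U).
\end{equation}
Then $f$ is harmonic.
\item[\rm2.] For every choice of $R$ and $\rho$, this becomes false if $\kappa$ is replaced by $\kappa'$.
\end{enumerate}
\end{theorem}

\begin{remarks}
Let $f$ be continuous and $(\mu,r)$-median, and let $0<\theta\le1$.

1. If $U=\R^d$ and $r\le1$, then $f=O(e^{\kappa|x|})$ implies that $f$ is harmonic.

2. If $U=\R^d$ and $r\le\theta|\cdot|+M$, it suffices that $f=O(|x|^{\kappa/\theta})$. For $\theta=1$ this is a Liouville theorem, since we shall have $\kappa<1$. If $r$ is locally bounded and $r=o(|x|)$, it follows that the continuous median functions of polynomial growth are exactly the harmonic polynomials.

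3. If $U$ is the unit ball and $r\le\theta(1-|x|)$, it suffices that $f=O((1-|x|)^{-\kappa/\theta})$. For $\theta=1$ there is no restriction on $r$.

4. We do not determine the best value of $\kappa$.
\end{remarks}

The known one-radius theorems which allow an arbitrary radius function require boundedness or a harmonic majorant. After work of Volterra, Kellogg, Baxter, Veech and others (see \cite{NV,Ku}), Hansen and Nadirashvili \cite{HN-acta} proved that a continuous $(\lambda,r)$-median function $f$ on a bounded domain is harmonic if $|f|$ has a harmonic majorant. They also obtained Liouville's theorem for bounded $f$ and $r\le|\cdot|+M$ \cite{HN-liou}, and showed that positivity cannot replace the majorant \cite{HN-veech}. A criterion of Fenton admits unbounded functions, but requires $r$ to be small in terms of the modulus of continuity of $f$ (see \cite{BD}). For constant $r$ one has a convolution equation, to which Fourier analysis applies (see \cite{Fl,Vo}). Theorem \ref{main} thus appears to be new already for volume means. It does not contain the theorem of \cite{HN-acta}.

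Less was known for spherical means. Littlewood's question whether bounded continuous $(\sigma,r)$-median functions on the unit disk are harmonic has a negative answer \cite{HN-circle}. For $d\ge3$, Heath \cite{He} gave a positive answer when $r$ has Lipschitz constant less than~$1$. The general problems, on the ball and on the whole space, are stated as open by Hansen and Nikolov \cite{HNi}; see also \cite{BD}. Both are settled by the bounded case of Theorem \ref{main}.

The proof also gives a local estimate, whose exponential order is optimal.

\begin{theorem}\label{stab}
There are $C,\kappa>0$, depending only on $d$, such that the following holds for $0<\ve<1$. If $f\colon B(0,1)\to[-1,1]$ is continuous and $(\mu,r)$-median on $B(0,1-\ve)$, where $r\le\ve$, then there is a harmonic polynomial $h$ with
$$
|f-h|\le Ce^{-\kappa/\ve}\qquad\text{on }B(0,1/2).
$$
\end{theorem}

For a domain $U\ne\R^d$, let $\delta:=\dist(\cdot,U^c)$, and let $k_U(x)$ be the distance of $x$ from a fixed point of $U$ in the quasihyperbolic metric $|dx|/\delta(x)$.

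\begin{corollary}\label{domain}
There are $\theta_0,\kappa>0$, depending only on $d$, such that a continuous $(\mu,r)$-median function $f$ on a domain $U\ne\R^d$ is harmonic provided $r\le\theta\delta$ and $|f|\le Ce^{\kappa k_U/\theta}$ for some $\theta\in(0,\theta_0]$ and $C>0$.
\end{corollary}

It remains to consider spherical means for $d\le2$. On the line, periodic functions are bounded counterexamples. In the plane, the logarithm which occurs in \cite{HNi} is the exact threshold. The first part of the next result is essentially contained in \cite{Ha,HNi}.

\begin{proposition}\label{plane}
\begin{enumerate}
\item[\rm1.] If $r\le1$, every continuous $(\sigma,r)$-median function $f$ on $\R^2$ with $f=o(\ln|x|)$ is constant.
\item[\rm2.] There are $r\colon\R^2\to(0,1]$ and a continuous $(\sigma,r)$-median function $f$ on $\R^2$ which is not harmonic and satisfies $f=O(\ln|x|)$.
\end{enumerate}
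\end{proposition}

Theorems \ref{main} and \ref{stab} rest on an oscillation estimate in a tube which is uniform in the radius function. For $x\in\R^n$, $n\ge3$, we write $x=(x_1,x^\perp)$. Given $M\ge2$ and $a\ge2$, let
$$
T:=\{|x_1|<145M,\ |x^\perp|<1\},\qquad K_a:=\{|x_1|\le a,\ |x^\perp|\le1-1/a\}.
$$

\begin{proposition}\label{tube}
There is $\ve=\ve(n,M)\in(0,1)$ with the following property. Let $f_1,f_2\colon\R^n\to[0,1]$ be continuous with $f_1+f_2\ge1$. Suppose that $f_i$ is $(\sigma,r_i)$-supermedian on $T$, where $0<r_i(x)\le|x_1|+M$, $i=1,2$. Then
$$
\min f_1(K_M)+\min f_2(K_M)\ge\ve .
$$
\end{proposition}

The proof, given in Section \ref{sec-tube}, compares two walks on spheres which stay in the sets where $f_1$ and $f_2$, respectively, are small. Their spheres have to cross, and the task is to turn these crossings into an overlap of positive volume. We use the transfinite sweeping of \cite{HN-acta} in probabilistic form, an $L^2$-estimate for superpositions of spheres in the spirit of Mitsis \cite{Mi}, and the classical level set arguments of De Giorgi and Moser.

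\section{Proof of Theorem \ref{main}}\label{sec-main}

We prove part 1, assuming Proposition \ref{tube}. Let $n:=d$ if $\mu=\sigma$, let $n:=d+2$ if $\mu=\lambda$, and let $P$ be the orthogonal projection of $\R^n$ onto $\R^d\subset\R^n$. By Archimedes' theorem, $P$ maps $\sigma_{x,t}$ to $\mu_{Px,t}$. So $f\circ P$ is $(\sigma,r\circ P)$-median in both cases.

For $x\ne0$, the density $p$ of $|y|$ under $\mu_{x,t}$ satisfies
\begin{equation}\label{dens}
p\le C/t\ \text{ if }t\le|x|,\qquad
p(u')\le(u'/u)^d\,p(u)\ \text{ if }\sqrt{|x|^2+t^2}\le u\le u'.
\end{equation}
Indeed, for spheres, $|y|^2=|x|^2+t^2+2t|x|\omega$, where the density of $\omega$ is a multiple of $(1-\omega^2)^{(d-3)/2}$ on $(-1,1)$. For balls, $p(u)$ is the area of the cap $S(0,u)\cap B(x,t)$ divided by the volume of $B(x,t)$, and the angle of this cap decreases for $u\ge|x|$.

The function $s\mapsto s^*:=s+\rho(s)$ is nondecreasing. We define
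$$
\omega_s(y):=\max\Bigl\{1,\Bigl(\frac{\rho(s)}{s^*-|y|}\Bigr)^{1/2}\Bigr\},\qquad
E(s):=\inf_h\sup_{|y|<s^*}\frac{|f(y)-h(y)|}{\omega_s(y)},
$$
where $h$ runs through the harmonic polynomials. We have $\omega_s=1$ on $B(0,s)$. If $s\le t\le u<s^*$, then $(u-t)/(t^*-t)\le(u-s)/(s^*-s)$. Hence $\omega_t\le\omega_s$ for $s\le t$, and $E$ is nondecreasing. Since $\rho(u)\ge s^*-u$ for $u\ge s$, we have $e^{\vp(|y|)}\le e^{\vp(s)}\omega_s(y)^2$. So, for $\kappa\le1/2$, (\ref{growth}) implies that
\begin{equation}\label{Egrowth}
E(s)\le Ce^{\kappa\vp(s)}.
\end{equation}

\begin{lemma}\label{step}
There are $c,\beta,\tau\in(0,1/2)$, depending only on $d$, with the following property. Suppose that $\rho(s)\le\tau s$ and
\begin{equation}\label{center}
r(x)\le s\qquad\text{for }|x|\le\rho(s).
\end{equation}
Then there is $s'<R$ such that $s<s'\le s+3\rho(s)$,
$$
\vp(s')\le\vp(s)+3/\beta\qquad\text{and}\qquad E(s)\le(1-c/4)E(s').
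$$
The mean value property of $f$ is needed only at points $x$ with $|x|<s^*$.
\end{lemma}

\begin{proof}
By scaling we may assume that $\rho(s)=1$, so that $s\ge1/\tau$. Let $\alpha:=2^{-8}$. We shall choose constants $L,M,c,\beta,\tau$ in this order, with $\beta<\alpha/4$.

Put $s_1:=s^*-\alpha/2$. Then $\rho\ge\alpha/2$ on $[s,s_1]$ and $s^*\le s_1^*\le s+3$. Let $s'$ be the first $t\ge s_1$ such that $t=s_1^*$ or $\rho(t)=\beta$. Then $s'<R$ and $\vp(s')-\vp(s)\le3/\beta$. Let
$$
q(u):=\bigl((\beta/u)^{1/2}-1\bigr)^+,\qquad\text{so that}\quad\int_0^\infty q(u)\,du=\beta .
$$
In either case $\omega_{s'}(y)\le1+q(s_1^*-|y|)$ for $|y|<s_1^*$. Fix $E'>E(s')$. There is a harmonic polynomial $h$ such that $g:=(f-h)/E'$ satisfies
\begin{equation}\label{gbound}
|g(y)|\le1+q(s_1^*-|y|)\qquad(|y|<s_1^*).
\end{equation}
In particular, $|g|\le1$ on the layer $\Lambda:=\{s\le|y|\le s^*-\alpha\}$. Let
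$$
Z^\pm:=\{y\in\Lambda\colon\pm g(y)\ge1-2c\}.
$$

1. We claim that $\dist(Z^+,Z^-)\ge L$. Suppose that $y^\pm\in Z^\pm$ and $|y^+-y^-|<L$, and let $e:=y^+/|y^+|$. In a two-dimensional subspace of $\R^n$ containing $y^+$ and $y^-$, take the line through $se$ orthogonal to $e$. We place $T$ and $K_M$, scaled by the factor $1-3\alpha/4$, so that they have this line as axis and $se$ as center.

If $\tau$ is small, the points $y^\pm$ have distance at most $1-\alpha$ from the axis. So they lie in $K_M$ for some $M\ge3$ depending only on $L$. Again for small $\tau$, every $x\in T$ satisfies $s-1\le|Px|\le s_1$. Hence $r(Px)\le2$ and $B(Px,r(Px))\subset B(0,s_1^*)$.

Let $\ve:=\ve(n,M)$, $c:=\ve/8$, $N:=(147M)^2$, and $Q(x):=q(s_1^*-|Px|)$. We define
$$
f_{1,2}(x):=\min\bigl\{1,\ 1\pm g(Px)+2Q(x)+c\,(1-|x-se|^2/N)^+\bigr\}
$$
if $|Px|<s_1^*$, and $f_{1,2}(x):=1$ otherwise. By (\ref{gbound}), these functions are continuous and nonnegative, and $f_1+f_2\ge1$. Let $x\in T$ and $t:=r(Px)$. Then $Q(x)=0$, and $\sigma_{x,t}(Q)=0$ unless $t\ge\alpha/4$. In the latter case, (\ref{dens}) gives $2\sigma_{x,t}(Q)\le C\beta/t\le ct^2/N$ for small $\beta$. So $f_1$ and $f_2$ are supermedian on $T$. But $f_1(y^-)+f_2(y^+)\le6c<\ve$, contradicting Proposition \ref{tube}.

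2. Choose a continuous function from $S(0,s^*)$ to $[-c,c]$ which equals $\pm c$ within distance $L/3$ of $Z^\pm$. At a point $y\in\Lambda$, the harmonic measure of $S(0,s^*)\setminus B(y,L/3)$ is at most $C/L$, where $C=C(d)$. We fix $L$ so large that the Poisson integral of our function is at least $3c/4$ on $Z^+$ and at most $-3c/4$ on $Z^-$. Uniform approximation yields a harmonic polynomial $h_1$ with $|h_1|\le c$ on $B(0,s^*)$ and $\pm h_1\ge c/2$ on $Z^\pm$. The median function $G:=g-h_1$ satisfies
\begin{equation}\label{Gbound}
|G|\le1-c/2\ \text{ on }\Lambda,\qquad |G(y)|\le1+c+q(s^*-|y|)\ \text{ for }|y|<s^* .
\end{equation}

3. We show that $G\le1-c/4$ on $B(0,s)$. Otherwise $\tilde G(y):=G(y)+(c/8)(|y|/s^*)^2$ has a maximum $m_0>1-c/4$ on $B(0,s)$, attained at a point $x$. Let $t:=r(x)$. Then $\mu_{x,t}(\tilde G)>m_0$, so that $x\ne0$ by (\ref{center}). Moreover,
$$
|x|^2+t^2\le s^2+1\le(s+1/2)^2 .
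$$
This follows from (\ref{center}) if $|x|\le1$, and from $t\le s+1-|x|$ if $1\le|x|\le s$. Let $p$ be as in (\ref{dens}), and let $p_0$ be its infimum on $[s+1/2,s+3/4]$. For small $\tau$, we have $p\le2p_0$ on $[s^*-\alpha,s^*]$. By (\ref{Gbound}), $\tilde G-m_0$ is at most $-c/8$ on $\Lambda$, and at most $2c+q(s^*-|y|)$ for $s^*-\alpha<|y|<s^*$. Therefore
$$
0<\mu_{x,t}(\tilde G)-m_0\le-\frac{cp_0}{32}+2p_0(2c\alpha+\beta),
$$
which is impossible if $\beta\le c/128$.

The same argument applies to $-G$. For $s^*-\alpha<|y|<s^*$ we have $\omega_s\ge16$, and hence $|G|\le\omega_s/8$ by (\ref{Gbound}). Thus $|G|\le(1-c/4)\omega_s$ on $\{|y|<s^*\}$, and $E(s)\le(1-c/4)E'$.
\end{proof}

Suppose now that $f$ is not harmonic. Then $E(s_0)>0$ for some $s_0>0$. We claim that there are $c_0,C_0>0$, depending only on $d$, such that, for every $s$ sufficiently close to $R$, there is $\hat s\in[s,R)$ with
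\begin{equation}\label{contract}
E(s)\le(1-c_0)E(\hat s),\qquad\vp(\hat s)\le\vp(s)+C_0 .
\end{equation}
Iterating (\ref{contract}) and using (\ref{Egrowth}), we then obtain $E(s)\le C(1-c_0)^je^{\kappa(\vp(s)+jC_0)}$ for all $j$. If $\kappa$ is small, this gives $E(s)=0$, a contradiction which finishes the proof.

Let us first prove (\ref{contract}) for $R<\infty$. Then $\rho(s)\to0$ as $s\to R$, and we only have to dispense with (\ref{center}). This assumption was used solely for maximum points $x$ of $\tilde G$ with $|x|\le\rho(s)$. We return to the original scale and let $s>\max\{s_0,r(0)\}$. On $B(0,s_0)$ we have $|h|/E'\le1+|f|/E(s_0)$ and $|h_1|\le c$. So the functions $\tilde G$ which occur are equicontinuous at $0$. On the other hand,
$$
\tilde G(0)+\frac c{8R^2}\,\mu_{0,r(0)}(|\cdot|^2)\le\mu_{0,r(0)}(\tilde G)\le m_0 .
$$
Hence $B(0,\rho(s))$ contains no maximum point if $s$ is close to $R$.

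Finally, let $R=\infty$ and $s\ge2\rho(0)$. Then $s^*\le3s$ and $r\le|\cdot|+s/2$. Given $E'>E(4000s)$, choose $g=(f-h)/E'$ with $|g|\le1$ on $B(0,4000s)$, and truncate it at $\pm1$ outside this ball. We apply Proposition \ref{tube} with $M=2$, scaled by $6s$, to $(1\pm g\circ P)/2$. It shows that the oscillation of $g$ on $B(0,3s)$ is at most $2-2\ve(n,2)$. So
$$
E(s)\le(1-\ve(n,2))\,E(4000s).
$$
If $\rho(t)>\tau t$ on $[s,4000s]$, then $\vp(4000s)-\vp(s)\le\tau^{-1}\ln4000$, and (\ref{contract}) holds. Otherwise let $t$ be the first point of this interval with $\rho(t)\le\tau t$. Then $\vp(t)-\vp(s)\le\tau^{-1}\ln4000$, $E(s)\le E(t)$, and (\ref{center}) holds for $t$. So (\ref{contract}) follows from Lemma \ref{step}.

\section{Examples}\label{sec-ex}

Part 2 of Theorem \ref{main} follows from a quantitative form of Littlewood's example. Let $s_0:=0$ and $s_{j+1}:=s_j+\rho(s_j)/10$. Then $s_j\uparrow R$, $|\rho-\rho(s_j)|\le\rho(s_j)/10$ on $[s_j,s_{j+1}]$, and $\vp(s_j)\ge j/11$. Given $A>1$, let $F$ be affine on each of these intervals with $F(s_j)=(-A)^j$, and let $f(x):=F(|x|)$. Then $f$ is not harmonic, and $|f(x)|\le A^{1+11\vp(|x|)}$.

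Let $s_j\le|x|<s_{j+1}$, $i\in\{j+2,j+3\}$, and $t_i:=s_i-|x|$. Then $t_i\le\rho(|x|)/2$ and $s_i-s_{i-1}\ge t_i/5$. So $\mu_{x,t_i}$ is carried by $B(0,s_i)$ and gives mass at least $c=c(d)>0$ to the set $\{|y|\ge(s_{i-1}+s_i)/2\}$. If $A>4/c$, we obtain
$$
(-1)^i\mu_{x,t_i}(f)\ge cA^i/2-A^{i-1}>A^{i-1}\ge|f(x)|.
$$
Hence $\mu_{x,r(x)}(f)=f(x)$ for some $r(x)$ between $t_{j+2}$ and $t_{j+3}$, and we may take $\kappa':=11\ln A$.

Taking $\rho=\ve$ and dividing $f$ by $A^{1+11/\ve}$, we also see that the error in Theorem \ref{stab} can be as large as $e^{-C/\ve}$.

\section{Proofs of Theorem \ref{stab} and Corollary \ref{domain}}

In Theorem \ref{stab} we may assume that $\ve\le\tau/2$ and that $f$ is a continuous function from $\R^d$ to $[-1,1]$. For $\rho=\ve$ we have $E\le1$, and Lemma \ref{step} gives $E(s)\le(1-c/4)E(s+3\ve)$ for $1/2\le s\le1-2\ve$. The theorem follows by iteration.

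To prove the corollary, let $e(x,t)$ be the uniform distance on $B(x,t)$ from $f$ to the harmonic polynomials. If $B(x,5t)\subset U$, then
\begin{equation}\label{glue}
e(x,4t)\le C\sup\{e(y,t/2)\colon y\in B(x,4t)\}.
\end{equation}
Indeed, let $F$ be the convolution of $f$ with a standard radial mollifier of radius $t/2$. Then $|f(y)-F(y)|+t^2|\Delta F(y)|\le Ce(y,t/2)$, and it suffices to compare $F$ with its Poisson integral on $B(x,4t)$.

Let $L$ be large, $\theta\le\theta_0:=1/(10L)$, $t(x):=L\theta\delta(x)$, and $D(x):=e(x,t(x))$. For $y\in B(x,4t(x))$ we have $t(y)\ge t(x)/2$, $r(y)\le2t(x)/L$, and $k_U(y)\le k_U(x)+8L\theta$. Theorem \ref{stab}, applied on $B(x,4t(x))$ with $\ve=1/(2L)$, and (\ref{glue}) show that, for a suitable $L=L(d)$,
$$
D(x)\le\tfrac13\sup\{D(y)\colon y\in B(x,4t(x))\}.
$$
With $\kappa:=1/(8L)$, iteration and the growth assumption give $D(x)\le C_x(e/3)^j$ for all $j$. So $D=0$, and $f$ is harmonic.

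\section{Proof of Proposition \ref{plane}}

1. For $\ve>0$, the function $f+\ve\ln^+|\cdot|$ attains a minimum, and it is median outside $B(0,2)$. So a minimum point of least modulus lies in $B(0,2)$. Letting $\ve\to0$, we get $f\ge\min f(B(0,2))$. The same holds for $-f$, so $f$ is bounded. By \cite[Theorem 1.1]{Ha}, bounded continuous $(\sigma,r)$-median functions on $\R^2$ with $r\le|\cdot|+M$ are constant.

2. By the intermediate value theorem, it suffices to construct a continuous function $f=O(\ln|x|)$ such that, for every $x$, there are $t,t'\in(0,1]$ with
\begin{equation}\label{two}
\sigma_{x,t}(f)<f(x)\le\sigma_{x,t'}(f).
\end{equation}
As in \cite{HN-circle}, we use successive generations of thin annuli. There are three ingredients.

(a) For $0<\ve\le1/5$ and $p\in\frac14\mathbb Z^2$, let $\ve_p:=\ve e^{-2|p|}$, and let
$$
f_0(x):=-\sum_pe^{-|p|}\ln\max\{|x-p|,\ve_p\}.
$$
Then $-C\ln(2+|x|)\le f_0(x)\le C\ln(1/\ve)$, and $f_0$ is harmonic outside the disks $B(p,\ve_p)$, which form generation $0$. All terms of $f_0$ are superharmonic, and $|x-p|\le1/5$ for some $p$. Hence
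\begin{equation}\label{gain}
\sigma_{x,t}(f_0)\le f_0(x)-e^{-|x|}/2\qquad(1/2\le t\le1).
\end{equation}

(b) There are continuous functions $u_0\ge u_1\ge\cdots$, tending to $-\infty$ locally uniformly, such that $0\le u_0\le C\ln(2+|x|)$ and $\sigma_{x,1}(u_{k+1})>u_k(x)$ for all $x$ and $k$. To see this, let $\Phi_j$ be the convex increasing function obtained from $u-\ln(1+u)$, $u\ge0$, by replacing it on $[0,j]$ by its tangent at $j$. The functions
$$
S_j(x):=\Phi_j(\ln^+|x|)+\ln(1+|x|^2),\qquad j\ge0,
$$
decrease to $-\infty$, and $S_j-S_{j+1}$ has compact support. For all their convex combinations $S$, the difference $\sigma_{x,1}(S)-S(x)$ is bounded below by one strictly positive continuous function. So it suffices to insert sufficiently many convex combinations between $S_j$ and $S_{j+1}$. We put $v_k:=u_k+C\ln(1/\ve)$, so that $v_0\ge f_0$.

(c) On a compact set, every continuous function $\chi$ can be approximated uniformly by continuous functions which are harmonic outside finitely many closed disks whose radii have an arbitrarily small sum. Indeed, we may assume that $\chi\in C_c^\infty(\R^2)$. Then $\chi$ is the locally uniform limit, as $h\to0$, of the Riemann sums
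$$
\frac{h^2}{2\pi}\sum_{y\in h\mathbb Z^2}\Delta\chi(y)\ln\max\{|x-y|,h^3\}.
$$

Let $D=B(p,a)$, $a\le1/5$, be a disk of generation $k$, and let $O_D:=\{y\colon||y-p|-1|<2a\}$. By (b) and (c), there is a continuous function $F_D$ on $\overline{O_D}$ such that
$$
F_D\le v_{k+1},\qquad F_D<f_0\ \text{ on }\partial O_D,\qquad\sigma_{x,1}(F_D)>v_k(x)\ \text{ for }x\in D,
$$
and $F_D$ is harmonic in $O_D$ outside finitely many small disks meeting $O_D$. These disks are put into generation $k+1$. We can arrange that
\begin{equation}\label{thin}
\sum_D\int_{O_D}(v_0-f_0)(y)\,e^{|y|}\,dy\le\frac14,
\end{equation}
since generation $0$ contributes $O(\ve\ln(1/\ve))$, and the later contributions are at our disposal by (c).

Let $f$ be the pointwise maximum of $f_0$ and of all $F_D$, each on its domain. Every generation is locally finite and $v_k\to-\infty$, so $f$ is continuous. Moreover, $f_0\le f\le v_0$. By (\ref{gain}) and (\ref{thin}), the mean of $f$ on $\{y\colon1/2\le|y-x|\le1\}$ is less than $f_0(x)$. This yields $t$ in (\ref{two}).

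To find $t'$, choose one of the functions $f_0,F_D$ which equals $f$ at $x$. If it is harmonic near $x$, any small $t'$ will do. If not, $x$ lies in a disk $D'$ of some generation $k$ with $f(x)\le v_k(x)$. Then $\sigma_{x,1}(f)\ge\sigma_{x,1}(F_{D'})>f(x)$.

\section{Proof of Proposition \ref{tube}}\label{sec-tube}

In this section, $C$ and $c$ denote positive constants depending only on $n$ and $M$. We write $|A|$ for the volume of a set $A$, identify absolutely continuous measures with their densities, and let $\mathcal M$ be the Hardy--Littlewood maximal operator.

Balls are denoted by $b=B(x,r)$ and $b'=B(y,s)$, and $t:=|x-y|$. Let $\sigma_b:=\sigma_{x,r}$, and let $G_b$ be the Green function of $b$ with pole $x$, extended by $0$. Then $\Delta G_b=\sigma_b-\delta_x$, and $g_b:=2nr^{-2}G_b$ is a probability density. For a finite measure $m$ on a bounded set of pairs $(x,r)$, with total mass $\|m\|$, we put
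$$
v:=\int\sigma_b\,dm,\qquad w:=\int g_b\,dm,\qquad\tilde w:=\int\lambda_{x,4r}\,dm .
$$
If $p_b$ are probability densities supported in $B(x,nr)$, then $\lambda_{x,4r}(F)\le C\int p_b\,\mathcal MF$ for $F\ge0$. So, by duality,
\begin{equation}\label{dual}
\|\tilde w\|_q\le C\Bigl\|\int p_b\,dm\Bigr\|_q\qquad(q=2,3).
\end{equation}

\subsection*{Superpositions of spheres}

By the law of cosines, $\sigma_{0,r}*\sigma_{0,s}$ has the density $z\mapsto k(r,s,|z|)$, where
$$
k(r,s,t)=\frac{c_nA(r,s,t)}{t\,(rs)^{n-2}},\qquad A=a^{n-3},\qquad
a^2=\frac{(s^2-(r-t)^2)((r+t)^2-s^2)}{4t^2}
$$
for $|r-s|<t<r+s$. Outside this interval $k=A=0$, and at its positive endpoints we take the mean of the one-sided limits. The number $a$ is the height over $t$ of the triangle with sides $r,s,t$. Hence $a\le s$, and
\begin{gather}
k(r,s,t)\le\frac C{t\,s\,r^{n-2}}\,1_{\{|t-r|\le s\}},\label{kbound}\\
A(r,s,t)\text{ is nondecreasing in $s$ as long as }s^2\le r^2+t^2.\label{mono}
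\end{gather}

\begin{lemma}\label{cross}
For all $r,s$ and almost all $t$,
$$
\sigma_b(g_{b'})+\sigma_{b'}(g_b)-\int g_bg_{b'}\le Ck(r,s,t).
$$
\end{lemma}

\begin{proof}
By symmetry we may assume that $s\le r$. Since $\Delta g_b\le2nr^{-2}\sigma_b$, we have, for $0<u<1$,
$$
\sigma_{b'}(g_b)-\sigma_{y,us}(g_b)=\int(G_{b'}-G_{B(y,us)})\,\Delta g_b\le2nr^{-2}\sigma_b(G_{b'})\le\sigma_b(g_{b'}).
$$
Moreover, $g_{b'}=\int_0^1\sigma_{y,us}\,p(u)\,du$ with $p(u)\le Cu$. So the left side in the lemma is at most $2\sigma_b(g_{b'})\le C\int_0^1u\,k(r,us,t)\,du$.

It remains to see that $u\,k(r,us,t)\le Ck(r,s,t)$. For $u\ge1/2$ this follows from (\ref{mono}). For $u<1/2$ we may assume that $|t-r|\le s/2$. Then $a(r,s,t)^2\ge3s^2/16$, and the inequality follows from (\ref{kbound}).
\end{proof}

For $0<\gamma\le1/4$, let
$$
I_\gamma:=\iint_{r/2<s\le r,\ t<\gamma r}\frac{dm(b)\,dm(b')}{r^2\,t^{n-2}} .
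$$

\begin{lemma}\label{L2}
Suppose that the radii are bounded away from $0$ and that $I_\gamma<\infty$. Then
\begin{equation}\label{L2a}
\|v\|_2^2\le CI_\gamma+C\gamma^{-2}\|\tilde w\|_2^2 .
\end{equation}
Moreover, there is $C_\gamma=C(n,\gamma)$ such that, for all continuous $\psi\ge0$,
\begin{equation}\label{L2b}
v(\psi)\le\bigl(CI_\gamma^{1/2}+\gamma\|\tilde w\|_2\bigr)\|\psi\|_2+C_\gamma\int\psi\tilde w .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\tau\le\tau_0\le\gamma^2/4$, $r':=(1+\tau)r$, $s':=(1+\tau)s$, and $v_\tau:=\int\sigma_{x,r'}\,dm$. We omit the argument $t$ of $k$ and $A$. The kernels to be integrated are symmetric in $b,b'$, so we may assume that $s\le r$.

If $t<\gamma r$, then $k(r',s')$ vanishes unless $s>r/2$, and it is at most $Cr^{-2}t^{2-n}$ by (\ref{kbound}). If $t\ge\gamma r$, then
\begin{equation}\label{far}
\gamma\,k(r',s')\le\frac C{s\,r^{n-1}}1_{\{|t-r'|\le2s\}}\le C\sigma_{x,r'}(\lambda_{y,4s}).
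\end{equation}
Radial mollification and dominated convergence show that $v_\tau\in L^2$ and
$$
\|v_\tau\|_2^2=\iint k(r',s')\,dm\,dm,\qquad\int vv_\tau=\iint k(r,s')\,dm\,dm .
$$
(For fixed $m$, the mollified kernels are $O(1/t)$, and they are bounded for $s\le r/2$.) Hence $\|v_\tau\|_2^2\le CI_\gamma+C\gamma^{-1}\int v_\tau\tilde w$, which gives (\ref{L2a}) for every $v_\tau$.

Next, let $\pi$ be the probability measure $d\tau/(\tau|\ln\tau_0|)$ on $[\tau_0^2,\tau_0]$. The number $\|v-v_\tau\|_2^2$ is the double integral of
$$
[k(r,s)-k(r,s')]+[k(r',s')-k(r',s)].
$$
The pairs with $t<\gamma r$ contribute at most $CI_\gamma$. Let $t\ge\gamma r$. By (\ref{mono}), the first bracket is at most $C\tau k(r,s)$. The second one vanishes if $|t-r'|>s'$. If $|t-r'|<s$, then $a(r',s')^2-a(r',s)^2\le C\tau s^2/\gamma^2$. Hence $A(r',s')-A(r',s)\le C\sqrt\tau\,s^{n-3}/\gamma$, the difference being $0$ for $n=3$. By (\ref{far}), the second bracket is then at most $C\gamma^{-2}\sqrt\tau\,\sigma_{x,r'}(\lambda_{y,4s})$.

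There remains the set $J$ of all $\tau\in[\tau_0^2,\tau_0]$ with $s\le|t-r'|\le s'$, where the spheres are nearly tangent. Let $\tau\in J$. Then $t\le3r$, and
$$
\tau r\le t-r-s\le\tau(r+s)\ \text{ if }t>r',\qquad
\tau(r-s)\le t-r+s\le\tau r\ \text{ if }t<r'.
$$
In the second case $r-s\ge t-\tau r\ge\gamma r/2$. So $J$ is contained in two intervals of logarithmic length at most $2s/(\gamma r)$. By (\ref{far}),
$$
\int_Jk(r',s')\,d\pi\le\frac{C\,1_{\{t\le3r\}}}{\gamma^2|\ln\tau_0|\,r^n}
\le\frac C{\gamma^2|\ln\tau_0|}\int\lambda_{x,4r}\lambda_{y,4s}.
$$
Altogether,
$$
\int\|v-v_\tau\|_2^2\,d\pi\le CI_\gamma+C\gamma^{-2}\sqrt{\tau_0}\sup_{0\le\tau\le\tau_0}\|v_\tau\|_2\|\tilde w\|_2
+\frac{C\|\tilde w\|_2^2}{\gamma^2|\ln\tau_0|}.
$$
By (\ref{L2a}), this is at most $CI_\gamma+\gamma^2\|\tilde w\|_2^2$ if $\tau_0=\tau_0(n,\gamma)$ is small. Since $\int v_\tau\,d\pi\le C_\gamma\tilde w$, we obtain (\ref{L2b}).
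\end{proof}

Without any lower bound on the radii, it follows that
\begin{equation}\label{L2c}
\|v\|_2^2\le C\|w\|_\infty\|m\| .
\end{equation}
Indeed, $w$ is lower semicontinuous, so $w\le\|w\|_\infty$ everywhere. The integrand of $I_{1/4}$ is at most $Cg_{b'}(x)$, so $I_{1/4}\le C\|w\|_\infty\|m\|$. Now apply (\ref{L2a}) and (\ref{dual}) to the part of $m$ where $r\ge r_0$, and let $r_0\to0$.

\subsection*{Walks on spheres}

Let $f$ be one of the functions $f_1,f_2$. For $x\in T$, let $r(x)$ be the largest $r\le|x_1|+M$ with $\sigma_{x,r}(f)\le f(x)$. This function is strictly positive and upper semicontinuous.

Let $X$ be Brownian motion with generator $\Delta$ and initial distribution $\nu$ on $T$. We define stopping times $\tau_\iota$ for countable ordinals $\iota$, and put $Y_\iota:=X_{\tau_\iota}$. Let $\tau_0:=0$. If $Y_\iota\in T$, let $\tau_{\iota+1}$ be the first time after $\tau_\iota$ at which $X$ hits $S(Y_\iota,r(Y_\iota))$; otherwise let $\tau_{\iota+1}:=\tau_\iota$. At limit ordinals we take the supremum.

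All these times are bounded by the exit time from a fixed ball. Their expectations cannot increase uncountably often. So, from some countable ordinal on, they are almost surely equal to one time $\tau_*$, and $X_{\tau_*}\notin T$. We define a measure on balls by
$$
m:=\mathbb E\sum_{\iota\colon Y_\iota\in T}\frac{r(Y_\iota)^2}{2n}\,\delta_{(Y_\iota,r(Y_\iota))}.
$$
By the strong Markov property, $w$ is the expected occupation density of $X$ up to $\tau_*$. Hence $\|m\|\le C$, $w$ is bounded by the Newtonian potential of $\nu$, and
\begin{equation}\label{lapw}
\Delta w=\operatorname{law}(X_{\tau_*})-\nu .
\end{equation}
Since $f$ is continuous, transfinite induction shows that $(f(Y_\iota))$ is a supermartingale. Its supremum $f^*\le1$ satisfies $\mathbb P(f^*>u)\le\nu(f)/u$, whence $\mathbb E(f^*)^2\le2\nu(f)$. Therefore
\begin{equation}\label{small}
v(f)\le\int f(x)\,dm\le\mathbb E(f^*\tau_*)\le C\,\nu(f)^{1/2}.
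\end{equation}

\begin{lemma}\label{flux}
Let $a\in\{M,12M\}$, let $\nu$ be carried by $K_a$, and let $\mathcal B$ be the set of balls with $x\in K_{5a}$ and $x_1+r\ge4a$. Then
$$
\int_{\mathcal B}\sigma_b(\{z\in K_{12a}\colon z_1\ge3a\})\,dm\ge c .
$$
The same holds with the direction of the first axis reversed.
\end{lemma}

\begin{proof}
The function $\vartheta(x^\perp):=\bigl((1-\frac1{5a})^2-|x^\perp|^2\bigr)_+^3$ satisfies $\Delta\vartheta\ge-N^2\vartheta$ for large $N$. Let $\chi\ge0$ be smooth, equal to $1$ on $(-\infty,4a]$ and to $0$ on $[5a,\infty)$, and let
$$
\Theta(x):=e^{Nx_1}(x_1+2a)_+^3\,\chi(x_1)\,\vartheta(x^\perp).
$$
This $C^2$-function is supported in $K_{5a}$, strictly positive on $K_a$, and subharmonic for $x_1<4a$. By (\ref{lapw}), $c\le\nu(\Theta)=\int g_b(-\Delta\Theta)\,dm$. The integrand is bounded. It equals $2nr^{-2}(\Theta(x)-\sigma_b(\Theta))$, and so it is nonpositive for $b\notin\mathcal B$. Hence $m(\mathcal B)\ge c$.

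For the balls of the walk in $\mathcal B$ we have $r\le6a$, and the ball of radius $1/(10a)$ about $(x_1+r,x^\perp)$ lies in $\{z\in K_{12a}\colon z_1\ge3a\}$. So this set has $\sigma_b$-measure at least $c$.
\end{proof}

We put
$$
K^+:=\{z\in K_{12M}\colon z_1\ge3M\},\qquad K^-:=\{z\in K_{144M}\colon z_1\le-36M\}.
$$

\subsection*{A covering lemma}

The next lemma is the main step. It says that the balls of a walk still cover most of $K^-$ after we discard those whose spheres have a large mean of a given concentrated function.

\begin{lemma}\label{cover}
Given $c_0,\eta>0$ and $L\ge1$, there are $\theta,\ve_1>0$, depending only on these numbers and on $n,M$, with the following property. Let $m$ belong to a walk whose initial distribution is uniform on a compact set $E\subset K^+$ with $|E|\ge c_0$. Let $\psi\ge0$ be continuous with compact support, $\|\psi\|_2\le L$, and $\|\psi\|_1\le\ve_1$. Then
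$$
\int_{\{\sigma_b(\psi)<1\}}g_b(z)\,dm(b)\ge\theta
$$
for all $z\in K^-$ outside a set of measure at most $\eta$.
\end{lemma}

\begin{proof}
We call a ball \emph{bad} if $\sigma_b(\psi)\ge1$. We shall choose a small $\gamma$ and then $\ve_1$. Fix a small dyadic number $\ell_0$; no constant will depend on it.

1. \emph{Capacity of the bad centers.} We consider dyadic cubes $Q$ of side $\ell=\ell(Q)\in[\ell_0,146M]$. Let $N_Q$ be the compact set of all $x\in\overline Q$ which are centers of a bad ball with radius in $[\ell,2\ell]$. Only finitely many $N_Q$ are nonempty. Let $c_Q$ be the infimum of
$$
\mathcal E_Q(\zeta):=\int\bigl(\ell^2|\nabla\zeta|^2+\gamma^{-2}\zeta^2\bigr)
$$
over all $\zeta\in C_c^\infty(\R^n)$ with $0\le\zeta\le1$ and $\zeta=1$ near $N_Q$. Clearly $c_Q\le C\gamma^{-2}|Q|$.

The equilibrium measure of $N_Q$ for $-\ell^2\Delta+\gamma^{-2}$ has mass $c_Q$ and potential at most $1$. The fundamental solution of this operator is at least $c\,\ell^{-2}t^{2-n}$ at distances $t\le4\gamma\ell$. Attaching to each $x\in N_Q$ its largest bad radius in $[\ell,2\ell]$, we turn the equilibrium measure into a measure $m_Q$ on bad balls.

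We \emph{keep} $Q$ if $\sum_{Q'\supsetneq Q}c_{Q'}/|Q'|\le\gamma^{-2}$, and let $\Omega$ be the union of the other cubes. Summing over the kept cubes, we define
$$
\bar m:=\sum m_Q,\qquad W:=\sum c_Q|Q|^{-1}1_Q .
$$
Then $\|W\|_1=\|\bar m\|$, $W\le C\gamma^{-2}$, and $W>\gamma^{-2}$ on $\Omega$.

Let us apply Lemma \ref{L2} to $\bar m$. For fixed $b$, the balls $b'$ in the definition of $I_\gamma$ come from at most $C$ cubes, whose sides lie in $(r/4,r]$. The bound on the potentials therefore gives $I_\gamma\le C\|\bar m\|$. By (\ref{dual}), $\|\tilde w\|_q\le C\|W\|_q$ for $q=2,3$. Since all balls are bad, (\ref{L2b}) yields
$$
\|\bar m\|\le CL\|\bar m\|^{1/2}+C'_\gamma\|\psi\|_{3/2}\|\bar m\|^{1/3}.
$$
As $\|\psi\|_{3/2}\le\ve_1^{1/3}L^{2/3}$, we can choose $\ve_1$ so that $C'_\gamma\|\psi\|_{3/2}\le1$. Then $\|\bar m\|\le CL^2$, where $C$ is independent of $\gamma$. So there are admissible functions $\zeta_Q$ for the kept cubes, with $\zeta_Q=0$ if $N_Q=\emptyset$, such that
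\begin{equation}\label{pack}
\sum\mathcal E_Q(\zeta_Q)\le CL^2,\qquad\text{and moreover}\qquad|\Omega|\le CL^2\gamma^2 .
\end{equation}

2. \emph{Good points.} Let $\xi$ be the maximum of all $\zeta_Q$. For $j\in\mathbb N$, let $\xi_j$ be the maximum of those with $\ell(Q)\ge2^{-j}/(8n)$, and let
$$
e_j(z):=4^{-j}\lambda_{z,2^{3-j}}(|\nabla\xi_j|^2).
$$
By (\ref{pack}), $\int\xi^2\le CL^2\gamma^2$ and $\sum_j\int e_j=\sum_j4^{-j}\int|\nabla\xi_j|^2\le CL^2$. With $H:=2CL^2/\eta$, we call $z\in K^-$ \emph{good} if
$$
\sum_je_j(z)\le H\qquad\text{and}\qquad\mathcal M(\xi^2+1_\Omega)(z)\le\gamma .
$$
The other points of $K^-$ have measure at most $\eta/2+CL^2\gamma$, which is at most $\eta$ for small $\gamma$.

Fix a good point $z$. Let $N$ be the union of all $N_Q$ with $\dist(z,Q)\le3\ell(Q)$. For small $\gamma$, these cubes are kept, since $\mathcal M1_\Omega(z)\le\gamma$. Hence
\begin{equation}\label{near}
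\xi_j=1\quad\text{near}\quad\{y\in N\colon|y-z|\ge2^{-j-2}\}.
\end{equation}

3. \emph{Avoiding $N$.} Let $u$ be the Green potential of $1_E$ in $T\setminus N$, extended by $0$. Let
$$
A_j:=\{y\colon2^{-j}\le|y-z|\le2^{1-j}\},\qquad a_j:=\max\{a\colon|\{u\ge a\}\cap A_j|\ge|A_j|/2\}.
$$
Fix an open cylinder $T'$ with $K_{144M}\subset T'\Subset T$, and $j_0=j_0(M)$ such that $B(z,2^{3-j_0})\subset T'\setminus K^+$. We claim that, for small $\gamma$,
\begin{equation}\label{median}
a_j\ge\theta_1\qquad(j\ge j_0),
\end{equation}
where $\theta_1>0$ depends only on $n,M,c_0,L,\eta$.

Let $\chi$ be a Lipschitz function with compact support in $T\setminus N$. Testing $-\Delta u=1_E$ with $\chi^2/(u+\ve)$ and letting $\ve\to0$, we get, with $0/0:=0$,
\begin{equation}\label{log}
\int_E\frac{\chi^2}u+\frac12\int\chi^2\frac{|\nabla u|^2}{u^2}\le2\int|\nabla\chi|^2 .
\end{equation}
Consider open sets $D'\Subset D\subset T$, where $D'$ is a Lipschitz domain. Let $0\le\zeta\le1$ be Lipschitz, with $\zeta=1$ near $N\cap D$ and $\int_D|\nabla\zeta|^2\le H'$, and let $c'>0$. If $\int_D\zeta^2$ is small enough, then, for all $a>0$,
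\begin{equation}\label{DG}
|\{u\ge a\}\cap D'|\ge c'\quad\Longrightarrow\quad|\{u<2^{-I}a\}\cap D'|\le c'.
\end{equation}
Here the integer $I$ and the required smallness depend only on $H'$, $c'$, and the geometry of $D',D$.

To prove this, apply (\ref{log}) to the product of $1-\zeta$ and a cutoff function. It shows that the functions
$$
F_i:=(1-\zeta)\min\{1,(2^{i+1}u/a-1)^+\}
$$
are bounded in $H^1(D')$, uniformly in $i$ and $a$. If (\ref{DG}) fails and $0\le i<I$, then $F_i=0$ on a subset of $D'$ of measure $c'$, and $F_i\ge1/2$ on a subset of measure $c'/2$. The $L^1$-Poincar\'e inequality for $\min\{F_i,1/2\}$ and the Cauchy--Schwarz inequality give $|\{0<F_i<1/2\}\cap D'|\ge c''$, where $c''>0$ does not depend on $i$. Apart from the small set $\{\zeta>1/2\}$, this set is contained in $\{2^{-i-1}a<u<2^{-i}a\}$. The latter sets are disjoint, so $I\le2|D'|/c''$. Thus (\ref{DG}) holds for any larger $I$.

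We now derive (\ref{median}) from three estimates.

(i) Take $D':=T'\setminus B(z,2^{-j_0})$, $D:=T\setminus B(z,2^{-j_0-1})$, and $\zeta:=\xi_{j_0}$. The geometry is uniform in $z$, $\int|\nabla\zeta|^2\le CL^2$, and $\int\zeta^2\le CL^2\gamma^2$. By (\ref{near}) and (\ref{log}), the integral of $1/u$ over $E\cap\{\zeta\le1/2\}$ is at most $CL^2$. So $u\ge cc_0/L^2$ on a subset of $E$ of measure $c_0/2$. By (\ref{DG}), $a_{j_0}\ge\theta_2>0$.

(ii) For $j\ge j_0$, let $D'$ be the interior of $A_j\cup A_{j+1}$, $D:=\{2^{-j-2}<|y-z|<2^{2-j}\}$, and $\zeta:=\xi_j$. After rescaling by $2^j$, we have $\int_D|\nabla\zeta|^2\le CH$ and $\int_D\zeta^2\le C\gamma$, since $z$ is good. So (\ref{DG}) gives $a_{j+1}\ge\theta_3a_j$, where $\theta_3>0$ depends only on $H$ and $n$.

(iii) There is $c_1>0$ such that $a_l\ge ca_j$ whenever $j_0\le j<l$ and $\sum_{i=j}^le_i(z)\le c_1$. Indeed, let $F\subset A_j$ be compact with $|F|\ge|A_j|/3$ and $u\ge a_j$ on $F$. Let $D:=\{2^{-l-1}<|y-z|<2^{2-j}\}$. Since $n\ge3$, Brownian motion starting in $A_l$ hits $F$ before leaving $D$ with probability at least $c_2=c_2(n)>0$.

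The set $N\cap D$ is covered by the sets $N^i:=N\cap(A_{i-1}\cup A_i\cup A_{i+1})$, $j\le i\le l$. The mean of $\xi_i$ on $B(z,2^{3-i})$ is at most $\sqrt\gamma\le1/2$. By (\ref{near}) and Poincar\'e's inequality, the Newtonian capacity of $N^i$ is therefore at most $C2^{-i(n-2)}e_i(z)$. For $y\in N^i$, the mean of $|\cdot-y|^{2-n}$ on $A_l$ is at most $|z-y|^{2-n}\le C2^{i(n-2)}$. So the probability of hitting $N\cap D$, averaged over the starting points in $A_l$, is at most $Cc_1$. For small $c_1$, it is at most $c_2/2$ on half of $A_l$. There $u\ge c_2a_j/2$, because $u$ is superharmonic on $D\setminus N$.

Starting from $j_0$, we use (iii) as long as the sum of the $e_i(z)$ does not exceed $c_1$. Then we use (ii), at most twice, to get past the index at which the sum exceeds $c_1$, and start again. This happens at most $H/c_1$ times. Together with (i), this proves (\ref{median}).

4. \emph{Conclusion.} Let $w'$ be the integral of $g_b\,dm$ over the balls which are not bad or have radius less than $\ell_0$. A bad ball of the walk which has radius at least $\ell_0$ and meets $B(z,\ell_0)$ has its center in $N$. So all the time which $X$ spends in $B(z,\ell_0)$ before leaving $T\setminus N$ is counted in $w'$. By the symmetry of the Green function, $w'\ge u/|E|$ almost everywhere on $B(z,\ell_0)$.

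By (\ref{median}), we have $w'(z)\ge\theta:=\theta_1/|K^+|$ at every good Lebesgue point $z$ of $w'$. Thus $|\{w'<\theta\}\cap K^-|\le\eta$. As $\ell_0\to0$, the functions $w'$ decrease almost everywhere to the integral in the lemma, and the proof is complete.
\end{proof}

\subsection*{End of the proof}

Suppose that there are $p_1,p_2\in K_M$ with $f_i(p_i)\le\ve$. We shall reach a contradiction if $\ve$ is small in terms of $n$ and $M$.

1. Run the walk for $f_i$ from $p_i$, and restrict its measure to the set $\mathcal B$ of Lemma \ref{flux}, with $a=M$. The balls in question have $x_1\ge3M/2\ge M+1$. So the corresponding steps begin after $X$ has hit $S(p_i,1)$, and the restricted measure satisfies $w\le C$. By (\ref{L2c}), Lemma \ref{flux}, and (\ref{small}), it also satisfies $\|v\|_2\le C$, $v(K^+)\ge c$, and $v(f_i)\le C\ve^{1/2}$. For small $\ve$, the sets
$$
E_i:=\{x\in K^+\colon f_i(x)\le\ve^{1/4}\}
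$$
therefore have measure at least $c_0=c_0(n,M)>0$.

2. Let $m_i$ belong to the walk for $f_i$ which starts with the uniform distribution on $E_i$. Its occupation density is at most $C$. Let $m$ be the average of the translates of $m_2$ with respect to a mollifier of very small radius. From now on, $v$ and $w$ refer to $m$; they are smooth and have compact support. With $\beta:=C\ve^{1/8}$, we obtain from (\ref{L2c}), Lemma \ref{flux} for $a=12M$ in the reverse direction, and (\ref{small}) that
\begin{equation}\label{data}
\|v\|_2\le C,\qquad\int_{K^-}v\ge c,\qquad\int f_2v\le\beta,\qquad\int f_1(x)\,dm_1\le\beta .
\end{equation}
By (\ref{lapw}), $w$ is subharmonic on $\{z_1<2M\}$.

Let $b$ be a ball with $r\le|x_1|+M$ which meets $K^-$. Then $x_1<0$, and hence $b\subset\{z_1\le M\}$. So $g_b(w)\le\sigma_b(w)$. Integrating Lemma \ref{cross} with respect to $dm(b')$, which is legitimate because $m$ has been mollified, we obtain
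\begin{equation}\label{fill}
g_b(v)\le g_b(v)+\sigma_b(w)-g_b(w)\le C\int k(r,s,t)\,dm(b')=C\sigma_b(v).
\end{equation}

3. Fix a small $\eta>0$, and let $\Lambda:=\beta^{-1/4}$ and $\psi:=(v-\Lambda f_1)^+/\eta$. Since $f_1+f_2\ge1$, we have $\eta\psi\le f_2v+(v-\Lambda)^+$. By (\ref{data}),
$$
\|\psi\|_2\le C/\eta,\qquad\|\psi\|_1\le(\beta+C/\Lambda)/\eta .
$$
So, if $\ve$ is small in terms of $\eta$, Lemma \ref{cover} applies to $m_1$ and $\psi$, with a number $\theta$ which does not depend on $\ve$.

The balls with $f_1(x)>\beta^{1/2}$ have $m_1$-measure at most $\beta^{1/2}$. For small $\ve$, their contribution to $\int g_b\,dm_1$ is hence less than $\theta$ outside a set of measure $\eta$. Thus every point of $K^-$, outside a set of measure $2\eta$, is an interior point of a ball $b$ of the walk such that $\sigma_b(\psi)<1$ and $\sigma_b(f_1)\le f_1(x)\le\beta^{1/2}$. Such a ball satisfies $\sigma_b(v)\le\eta+\beta^{1/4}\le2\eta$. By (\ref{fill}), there are finitely many balls $b_i=B(x^i,r_i)$, with union $V$, such that
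$$
g_{b_i}(v)\le C\eta\qquad\text{and}\qquad|K^-\setminus V|\le3\eta .
$$

4. Let $0<\alpha<1/2$, and let $V'$ be the union of the balls $b_i':=B(x^i,(1-\alpha)r_i)$. It is known that $|V'|\ge(1-\alpha)^n|V|$ (cf.\ \cite{HP}). Indeed, if the radii are in decreasing order, the homothety from $b_i$ onto $b_i'$ maps $b_i\setminus\bigcup_{j<i}b_j$ into $b_i'\setminus\bigcup_{j<i}b_j'$. So $|V\setminus V'|\le C\alpha$.

For $y\in b_i'$, we have $g_{b_i}\ge c\alpha r_i^{-n}$ on $B(y,\alpha r_i/2)$. So the mean of $v$ on this ball is at most $C\alpha^{-n-1}\eta$. By Besicovitch's covering theorem, $\int_{V'}v\le C\alpha^{-n-1}\eta$. Using (\ref{data}), we conclude that
$$
c\le\int_{K^-}v\le C(\eta+\alpha)^{1/2}+C\alpha^{-n-1}\eta .
$$
This is false if we choose first $\alpha$ and then $\eta$ sufficiently small. Proposition \ref{tube} is proved.

\begin{thebibliography}{99}

\bibitem{BD} K.~Biswas and U.~Dewan. Restricted mean value property on Riemannian manifolds. arXiv:2307.05215.

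\bibitem{Fl} L.~Flatto. The converse of Gauss's theorem for harmonic functions. {\em J. Differential Equations}, 1:483--490, 1965.

\bibitem{HP} P.~Hagelstein and I.~Parissis. Solyanik estimates in harmonic analysis. In {\em Special functions, partial differential equations, and harmonic analysis}, pages 87--103. Springer, 2014.

\bibitem{Ha} W.~Hansen. A strong version of Liouville's theorem. {\em Amer. Math. Monthly}, 115:583--595, 2008.

\bibitem{HN-acta} W.~Hansen and N.~Nadirashvili. A converse to the mean value theorem for harmonic functions. {\em Acta Math.}, 171:139--163, 1993.

\bibitem{HN-circle} W.~Hansen and N.~Nadirashvili. Littlewood's one circle problem. {\em J. London Math. Soc. (2)}, 50:349--360, 1994.

\bibitem{HN-liou} W.~Hansen and N.~Nadirashvili. Liouville's theorem and the restricted mean value property. {\em J. Math. Pures Appl. (9)}, 74:185--198, 1995.

\bibitem{HN-veech} W.~Hansen and N.~Nadirashvili. On Veech's conjecture for harmonic functions. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 22:137--153, 1995.

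\bibitem{HNi} W.~Hansen and N.~Nikolov. One-radius results for supermedian functions on $\R^d$, $d\le2$. arXiv preprint, 2009.

\bibitem{He} D.~Heath. Functions possessing restricted mean value properties. {\em Proc. Amer. Math. Soc.}, 41:588--595, 1973.

\bibitem{Ku} N.~Kuznetsov. Mean value properties of harmonic functions and related topics (a survey). {\em J. Math. Sci.}, 242:177--199, 2019.

\bibitem{Li} J.~E.~Littlewood. {\em Some problems in real and complex analysis}. Heath, Lexington, 1968.

\bibitem{Mi} T.~Mitsis. On a problem related to sphere and circle packing. {\em J. London Math. Soc. (2)}, 60:501--516, 1999.

\bibitem{NV} I.~Netuka and J.~Vesel\'y. Mean value property and harmonic functions. In {\em Classical and modern potential theory and applications}, pages 359--398. Kluwer, Dordrecht, 1994.

\bibitem{Vo} V.~V.~Volchkov. The final version of the mean value theorem for harmonic functions. {\em Math. Notes}, 59:247--252, 1996.

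\end{thebibliography}
\end{document}
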